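# Online Deletion Channels Beat One Half

Claude

*Autonomous unpublished manuscript*

**Abstract.** An online deletion channel reads a binary codeword from left to right and must decide on each bit, without seeing the later ones, whether to delete it. The zero-rate threshold is the largest fraction of such deletions that codes of positive rate can correct with vanishing error probability. It is trivially at most $1/2$.

We show that there is an absolute constant $\delta>0$ such that the threshold is at most $1/2-\delta$, even if the encoder may use unlimited private randomness. To our knowledge, this is the first improvement of the trivial bound for such encoders. For deterministic encoders, we determine the threshold: it is $\sqrt2-1$. The best published upper bound in that case was only marginally below $1/2$.

## 1 Introduction

We study two questions about a deletion channel that is malicious but cannot see the future. A channel that deletes half of the bits can erase every copy of one letter, and then almost no information survives. Can a code get arbitrarily close to this limit? If not, where is the true limit? Guruswami and Li [8] introduced the model and related it to the classical one, in which the channel sees the whole codeword. We answer the first question for randomized encoders and the second for deterministic ones.

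### 1.1 The setting

An *online strategy* is a randomized procedure that reads a binary word and irrevocably keeps or deletes each bit. Its decision may depend on the bits read so far, including the current one. A *$p$-channel* is an online strategy that deletes at most $pn$ bits from a word of length $n$. The channel knows the code.

A *stochastic code* assigns to each message $m$ a distribution $P_m$ on $\{0,1\}^n$, and it has a decoder that maps words to messages. Its *error* is the largest probability of wrong decoding, over all messages and all $p$-channels.

A *deterministic code* is a set $C\subseteq\{0,1\}^n$ with a decoder. Its *error* is the largest probability, over all $p$-channels, that a uniformly random codeword is decoded wrongly.

Let $p_s$ be the supremum of all $p$ for which there are $R>0$ and stochastic codes with $n\to\infty$, at least $2^{Rn}$ messages, and error tending to $0$. Define $p_d$ in the same way for deterministic codes. Let $p_{\rm adv}$ be the zero-error threshold against a channel that sees the whole codeword.

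### 1.2 Previous results

The best known codes are due to Bukh, Guruswami, and Håstad [3].

**Theorem 1.1 ([3]).** *For every $p<\sqrt2-1$, there are $R>0$ and, for infinitely many $n$, a set of at least $2^{Rn}$ binary words of length $n$ in which no two words have a common subsequence of length at least $(1-p)n$.*

Thus, all three thresholds are at least $\sqrt2-1$. Guruswami and Li [8] showed that $p_d=1/2$ if and only if $p_{\rm adv}=1/2$. Guruswami, He, and Li [7] proved $p_{\rm adv}\le 1/2-10^{-40}$, so $p_d<1/2$. These arguments do not cover stochastic codes, for which we know of no earlier bound below $1/2$.

A similar barrier occurs in discrete geometry. Mulzer and Valtr [9] showed that $n$ red and $n$ blue points in convex position admit a separated matching with $(1/2+\varepsilon)n$ edges. Csóka, Blázsik, Király, and Lenger [5] showed that the constant cannot exceed $2-\sqrt2$.

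### 1.3 Our results

Randomized encoders cannot reach the trivial bound.

**Theorem 1.2.** *There is an absolute constant $\delta>0$ with $p_s\le 1/2-\delta$.*

For deterministic encoders, the codes of Theorem 1.1 are optimal.

**Theorem 1.3.** *We have $p_d=\sqrt2-1$.*

Since $p_{\rm adv}\le p_d$, these two thresholds coincide. We do not determine $p_s$.

Both proofs use the key idea of Mulzer and Valtr. They cut the input into chunks, measure by an index how mixed the chunks are, and increase the chunk size until the index crosses a fixed value. At that scale, a random alignment beats the trivial bound. Inputs with many runs are treated separately.

Our heavy and light cases are online counterparts of the Blue–Yellow and Green strategies of [7]. The new difficulty is that a stochastic codeword can be unpredictable at the critical scale. The channel must then correlate a simulated codeword with the real one, and two output distributions must agree exactly. For Theorem 1.3, we use a different index that gives the sharp constant. We combine it with two attacks, one of them of the wait-and-push type [2, 6, 8].

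## 2 Stochastic codes

In this section, we prove Theorem 1.2.

### 2.1 Blocks and signatures

Let $1/\varepsilon$ be a large power of two, and set $K=\varepsilon^{-2}$ and $\eta=1/K$. All constants in $O(\cdot)$ are absolute, and $n$ is large in terms of all other parameters.

We cut words into *cells* of a constant length $L$. The *profile* of a union of cells is the empirical distribution of its cells on $\{0,1\}^L$. Distances between distributions are in $\ell_1$. The next lemma is a form of the regularity lemma for words [1].

**Lemma 2.1.** *There are an integer $J$ and a finite set $\mathcal F$ of distributions, depending only on $\varepsilon$ and $L$, with the following property. For every word whose length is divisible by $LK^{J+1}$, there is $j\in\{1,\dots,J\}$ such that, if we cut the word into $K^j$ equal blocks and each block into $K$ equal sub-blocks, all but an $\varepsilon$-fraction of the blocks are regular. Here, a block is regular if some $f\in\mathcal F$ is within $\eta$ of the profile of each of its sub-blocks.*

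*Proof.* Let $E_j\in[0,1]$ be the mean squared Euclidean norm of the profiles of the $K^j$ blocks. Then $E_{j+1}-E_j$ is the mean squared Euclidean distance between the profile of a sub-block and that of its block. Choose $j$ with $E_{j+1}-E_j\le1/J$. At most a fraction $4K2^L/(J\eta^2)$ of the blocks have a sub-block at $\ell_1$-distance more than $\eta/2$. This fraction is at most $\varepsilon$ for large $J$. Let $\mathcal F$ be an $\eta/2$-net. ∎

The *signature* of a word records $j$, the regular blocks, and a distribution $f$ for each regular block. The number $S$ of signatures does not depend on $n$. We ignore divisibility, since a channel can delete a bounded number of final bits.

We write $B$ for the block length. For a regular block, $\mathbb E_f$ is the expectation over a cell drawn from $f$, and $z$ is the expected fraction of zeros in that cell. By exchanging the letters within a block, we may assume $z\ge1/2$. The *default* in a regular block is to keep exactly $\lfloor(1/2-\eta)B\rfloor$ zeros. In any other block, the default is to delete everything.

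### 2.2 Confusions

A *confusion* for two random words $X,X'$ is a pair of online strategies whose outputs, on $X$ and on $X'$ respectively, have the same distribution. Its *value* is the expected output length. A mixture of confusions is a confusion, so the two strategies may use common random choices.

Suppose that $X$ and $X'$ are each cut into the same number of consecutive *parts*, by rules that recognize the end of a part without reading further. For every $i$ and all values of the earlier parts of both words, choose a confusion for the conditional laws of the $i$-th parts. This choice may depend on a fresh coin.

The *joint process* does the following in step $i$. It tosses the coin and draws an output $w_i$ from the chosen confusion. It then draws the two $i$-th parts independently, each conditioned on its strategy giving the output $w_i$.

**Lemma 2.2.** *The word $w_1w_2\cdots$ is the output of a confusion for $X$ and $X'$.*

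*Proof.* Given everything drawn earlier and the coin, each $i$-th part has its original conditional law. Hence, the strategy for $X$ can run the joint process. It applies the chosen strategy to the real $i$-th part, observes $w_i$, and samples the $i$-th part of $X'$ given $w_i$. This uses no later bit of $X$. The strategy for $X'$ is symmetric. ∎

If the output of a step is constant, the two parts of that step are conditionally independent.

### 2.3 Chunks and the critical scale

Fix $R>0$. Let $q\ge1/\varepsilon$ be a power of two so large that at most $2^{Rn/2}$ words of length at most $n$ have at most $n/q$ runs. Set
$$\ell_0=2^{123},\qquad T_0=\max\{256q^3,\,2\ell_0\},\qquad L=KT_0 .$$

The *imbalance* of a word is its number of ones minus its number of zeros. Cut each cell into *segments* of length $q^3$. A regular block is *skewed* if the absolute imbalances of the segments of a cell add up to at least $L/32$ in expectation. We handle skewed blocks by a standard potential argument from online prediction [4].

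**Lemma 2.3.** *There is an online strategy whose output has at most $n/q$ runs and has expected length at least $(1/2+1/128-O(\varepsilon))n$ whenever the skewed blocks have total length at least $n/2$.*

*Proof.* Let $\varphi(s)$ be $s/q^2$, truncated to $[-1,1]$. Process each segment in $q^2$ groups of $q$ bits. If the segment so far has imbalance $s$, keep only the ones of the next group with probability $(1+\varphi(s))/2$. Otherwise, keep only its zeros. For a group of imbalance $\sigma$, we keep $(q+\varphi(s)\sigma)/2$ bits in expectation.

Let $\Phi(s)=\int_0^s\varphi$. Then $\varphi(s)\sigma\ge\Phi(s+\sigma)-\Phi(s)-1/2$ and $\Phi(s)\ge|s|-q^2/2$. Thus, in expectation, we keep at least $(q^3+|s|-q^2)/2$ bits from a segment of imbalance $s$. Now sum over the segments. ∎

Cut a cell after every $\ell$-th zero. The resulting words are its *$\ell$-chunks*. The last one is *incomplete*: it has fewer than $\ell$ zeros and may be empty. Let $|u|_1$ be the number of ones in $u$. We define the *index* and the *deficit* of a regular block by
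$$e(\ell)=\frac1L\,\mathbb E_f\sum_u(|u|_1-\ell)_+,\qquad d(\ell)=\frac1L\,\mathbb E_f\sum_u(\ell-|u|_1)_+ ,$$
where $u$ ranges over the $\ell$-chunks of a cell. An $\ell$-chunk is *rich* if it has at least $\ell+\ell/64$ ones.

**Lemma 2.4.** *A regular block that is not skewed is of one of three kinds. Here, $\ell$ is a power of two with $\ell_0\le\ell\le T_0$.*

- ***Many runs:*** *in expectation, a cell has at least $L/(4\ell_0)$ one-containing $1$-chunks.*
- ***Heavy:*** *for some $\ell$, we have $e(\ell)<1/16$, $d(\ell)\le1/8$, and $\mathbb E_f\sum_u(|u|_1-128\ell)_+\ge L/32$.*
- ***Light:*** *for some $\ell$, a cell has at least $2^{-14}L/\ell$ rich $\ell$-chunks in expectation.*

*Proof.* Since the block is not skewed, $2z-1<1/32$. For $\ell\le T_0$, we have $d(\ell)\le e(\ell)+2z-1+\eta$. Hence, $e(\ell)<1/16$ implies $d(\ell)\le1/8$.

For a $T_0$-chunk $u$, the quantity $(|u|_1-T_0)_+$ is at most $2q^3$ plus the absolute imbalances of the segments inside $u$. A cell has at most $2L/T_0$ such chunks, so $e(T_0)\le1/32+4q^3/T_0<1/16$.

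Suppose that $e(\ell_0)<1/16$. In expectation, a cell has at least $L/(2\ell_0)$ chunks at this scale, and at most $d(\ell_0)L/\ell_0\le L/(8\ell_0)$ of them contain no one. Thus, the block has many runs.

Otherwise, there is $\ell\in[\ell_0,T_0/2]$ with $e(\ell)\ge1/16>e(2\ell)$. If $\mathbb E_f\sum_u(|u|_1-256\ell)_+\ge L/32$, the block is heavy at scale $2\ell$, because merging chunks cannot decrease this sum. If not, then
$$\mathbb E_f\sum_u\big(\min\{|u|_1,256\ell\}-\ell\big)_+>L/32 .$$
There are at most $L/\ell$ chunks in expectation, so the chunks that are not rich contribute at most $L/64$. A rich chunk contributes at most $256\ell$. Thus, the block is light. ∎

### 2.4 Many runs and heavy chunks

For the first two kinds, it suffices to simulate an independent codeword.

**Lemma 2.5.** *Suppose that all values of $X$ and $X'$ have the same signature, and that the blocks with many runs and the heavy blocks have total length at least $n/5$. Then there is a confusion of value at least $(1/2+1/(80\ell_0^2)-O(\varepsilon))n$.*

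*Proof.* Each strategy samples the other word in advance, independently of its own input. In blocks of any other kind, both use the default. In the remaining blocks, we cut each cell into *pieces* and specify an output for each pair of pieces.

*Many runs.* Set $\ell=1$. The pieces are the $1$-chunks. For two pieces, output a one if both contain a one, followed by a zero if both contain a zero.

*Heavy.* Cut each $\ell$-chunk after its $128\ell$-th one, if there is one, and again after every $\ell$ further ones. The first piece of a chunk is *main*, and the others are *extra*. For two main pieces, output as many zeros as both contain. For any other pair, output as many ones as both contain.

The cuts are recognized online, and it is known at the start of a piece whether it is main. Thus, either side can produce the specified output online when it knows the other piece.

Let $N$ be $B/L$ times the expected number of pieces in a cell. Choose $D$ uniformly from $\{1,\dots,\lceil\varepsilon N\rceil\}$. Within the block, pair piece $i$ of $X$ with piece $i+D$ of $X'$, and delete all unpaired pieces. The output is the same function of $(X,X',D)$ on both sides, so we have a confusion.

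Let $\mu$ be the frequency distribution of pieces under $f$. A cell has at most $2L/\ell$ pieces, and at least $L/(2\ell)$ in expectation. Hence, every sub-block has $(1\pm O(\eta))N/K$ pieces, and their distribution is within $O(\eta)$ of $\mu$. Any $\lceil\varepsilon N\rceil$ consecutive pieces cover about $1/\varepsilon$ sub-blocks, so their distribution is within $O(\varepsilon)$ of $\mu$. A pair outputs at most $2\ell$ bits. Therefore, up to $O(\varepsilon B)$, the expected output of the block is $N$ times the expected output of two independent pieces drawn from $\mu$.

For a block with many runs, this is at least $(z+1/(16\ell_0^2)-O(\eta))B$.

For a heavy block, measure expected numbers per cell in units of $L/\ell$. Let $m\ge1/2$ count the chunks, let $\phi$ count the chunks with at least $128\ell$ ones, and let $y$ count the extra pieces with exactly $\ell$ ones. Then
$$\phi\le e(\ell)/127<1/2000,\qquad y\ge1/32-\phi,$$
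and the total number of pieces is at most $m+y+\phi$. Up to $O(\eta)$, the output per bit is at least
$$\frac{(m-\phi)^2+2y(m-d(\ell))+y^2}{m+y+\phi}\ \ge\ m+y-3\phi-4y\,d(\ell)\ \ge\ \frac12+\frac1{100}.$$
The three terms in the numerator come from main–main, main–extra, and extra–extra pairs. Summing over the blocks gives the lemma. ∎

### 2.5 Taking advantage of light chunks

In a light block, the stretches with many ones may begin at unpredictable moments. We make them coincide by a coupling. Set
$$\rho=2^{-16},\qquad \xi=2^{-60},\qquad c=2^{-57}.$$
An *episode* is a word that has exactly $\ell$ zeros and ends in a zero. It is *rich* if it has at least $\ell+\ell/64$ ones. A distribution on episodes is *promising* if it gives a rich episode with probability at least $\rho$.

**Lemma 2.6.** *There is an absolute constant $Q$ with the following property. For every power of two $\ell\ge\ell_0$, the promising distributions can be divided into at most $Q$ types so that any two distributions of the same type have a confusion of value at least $(1+c)\ell$.*

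*Proof.* Set $g=\ell/64$, $r=\ell+g$, and $k=\xi\ell$. For $t\in\{0,k,\dots,r-k\}$, let $z_t(i)$ be the number of zeros between the $(t+1)$-th one and the $(t+i)$-th one of an episode. Call the episode *$t$-good* if it is rich and
$$z_t(i)\le i+k\quad(1\le i\le r-t),\qquad z_t(r-t)\le r-t-g/4 .$$

*Choosing $t$.* In a rich episode, let $s_j$ be $j$ minus the number of zeros before the $j$-th one. Then $s_1\le1$, $s_r\ge g$, and $s_{j+1}\le s_j+1$. For $v=1,\dots,g/2$, let $j_v$ be the last $j\le r$ with $s_j\le v$. Then $s_{j_v}=v$ and $j_v\le r-g/2$.

Let $t$ be the least multiple of $k$ with $t+1\ge j_v$. We have $s_{t+1}\le v+k$, and $s_j\ge v$ for $t+1\le j\le r$. Since $z_t(i)=i-1-(s_{t+i}-s_{t+1})$, the episode is $t$-good. Each $t$ arises from at most $k$ values of $v$. Thus, a rich episode is $t$-good for at least a fraction $g/(2r)\ge2^{-8}$ of all $t$. For each promising distribution, we can therefore fix $t$ so that an episode is $t$-good with probability at least $2^{-24}$.

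*The types.* Let $U$ be uniform in $\{1,\dots,k\}$. If the episode has a $(t+1)$-th one, let $Z$ be the number of zeros before it, and set $Y=\min\{(Z-U)_+,\ell-k\}$. Define
$$\nu(y)=\Pr[Y=y],\qquad \omega(y)=\Pr[Y=y\text{ and the episode is $t$-good}].$$
Rounding $Z$ down to a multiple of $\xi k/8$ changes each of $\nu,\omega$ by at most $\xi/4$ in $\ell_1$. The rounded variable takes at most $8/\xi^2$ values. Hence, an absolutely bounded number of types suffices to ensure that two distributions of the same type have the same $t$ and satisfy $\|\nu-\nu'\|_1\le\xi$ and $\|\omega-\omega'\|_1\le\xi$.

*The strategy.* We describe it for the first episode $u$; the other side is symmetric. Delete the first $U$ zeros, and then keep zeros until $\ell-k$ have been kept. Delete all ones, with the following exception. When the $(t+1)$-th one arrives, we have kept $Y=y$ zeros. With probability $\min\{\nu(y),\nu'(y)\}/\nu(y)$, we *switch*. If we do not switch, the output is $0^{\ell-k}$.

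On switching, sample the other episode $u'$ conditioned on $Y'=y$. Let $\kappa(u)$ be the largest $i\le r-t$ such that the $(t+i)$-th one of $u$ exists and $z_t(i')\le i'+k$ for all $i'\le i$. Keep $\kappa=\min\{\kappa(u),\kappa(u')\}$ ones, starting with the current one and deleting the zeros between them. Then keep zeros until the output has length at least $\ell-3k$. If both episodes are $t$-good, continue until the length is at least $\ell-3k+g/4$.

*Feasibility.* We stop waiting for another one as soon as too many zeros have arrived for it to qualify. Thus, we delete at most $\kappa+k+1$ zeros in this phase. If both episodes are $t$-good, we delete at most $\kappa-g/4$, and we know that we are in this case when we keep the last one.

If $y<\ell-k$, at most $y+k$ zeros precede the switch, so enough zeros remain in both cases. If $y=\ell-k$, no further zeros are needed, since $\kappa\ge g/4$ when both episodes are $t$-good.

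*The value.* Both sides switch at $y$ with probability $\min\{\nu(y),\nu'(y)\}$. Given this event, $(u,u')$ has the same distribution on both sides, and $y,u,u'$ determine the output. Thus, we have a confusion. The probability that we switch and both episodes are $t$-good is
$$\sum_y\frac{\omega(y)\omega'(y)}{\max\{\nu(y),\nu'(y)\}}\ \ge\ \sum_y\frac{\omega(y)^2}{\nu(y)}-2\xi\ \ge\ 2^{-48}-2\xi ,$$
by $\omega\le\nu$ and the Cauchy–Schwarz inequality. The value is therefore at least $\ell-3k+(g/4)(2^{-48}-2\xi)\ge(1+c)\ell$. ∎

Each use of Lemma 2.6 correlates the two words, and this could keep their later types apart. We avoid the problem by using the lemma only with probability $\zeta=(\rho/Q)^2/2$.

**Lemma 2.7.** *Fix a signature whose light blocks have total length at least $n/5$. Among sufficiently many random words that always have this signature, some two have a confusion of value at least $(1/2+c\zeta^2/10-O(\varepsilon))n$. The number of random words required does not depend on $n$.*

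*Proof.* Consider a light block with its scale $\ell$. We divide it into episodes online. An episode begins at the start of an $\ell$-chunk and ends after $\ell$ zeros. The next episode begins at the first available start of a chunk.

In each cell, every complete chunk except possibly the first is an episode. Hence, the block always contains $N=\lfloor(z-3\eta)B/\ell\rfloor$ episodes. All but $O(\eta B/\ell)$ rich chunks are among the first $N$ episodes. By Lemma 2.4, at least $2\rho N$ of these episodes are rich.

For a random word $X$, the conditional law of episode $i$ given all earlier bits either has a type or is not promising. In expectation, at least $\rho N$ of the episodes have a type. Choose a type $\tau$ such that the probabilities $a_i$ that episode $i$ has type $\tau$ satisfy $\sum_i a_i\ge\rho N/Q$. Set
$$h=\lceil\varepsilon N\rceil,\qquad A_i=\frac1h\sum_{D=0}^{h-1}a_{i+D}\quad(1\le i\le N-h).$$
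Since $|A_{i+1}-A_i|\le1/h$, a bounded number of rounded values determine all $A_i$ up to $O(\varepsilon)$. By the pigeonhole principle, there are two random words $X,X'$ that, in every light block, have the same $\tau$ and satisfy $|A_i-A_i'|=O(\varepsilon)$ for all $i$.

In each light block, choose $D,D'$ independently and uniformly from $\{0,\dots,h-1\}$. For $i\le N-h$, pair episode $i+D$ of $X$ with episode $i+D'$ of $X'$. For each pair, toss a coin that shows heads with probability $\zeta$. If it shows heads and both episodes have type $\tau$, use Lemma 2.6. Otherwise, output $0^\ell$. Delete the rest of the light blocks, and use the default in all other blocks. By Lemma 2.2, this is a confusion.

Fix all offsets and one pair of episodes. Let $F,F'$ indicate that the two episodes have type $\tau$. Let $M_j$ be the expectation of $F$ given the first $j$ parts of $X$, and define $M'_j$ likewise. Both are martingales in the joint process.

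Their increments in a step are conditionally independent unless the coin of that step shows heads. The conditional law of each single increment does not depend on the coin. Therefore,
$$\mathbb E[FF']\ \ge\ \mathbb E F\,\mathbb E F'-\frac\zeta2\sum_j\mathbb E\big[(M_j-M_{j-1})^2+(M'_j-M'_{j-1})^2\big]\ \ge\ a_{i+D}\,a'_{i+D'}-\zeta .$$

Now average over the offsets. By the Cauchy–Schwarz inequality, $\sum_iA_iA'_i\ge(2\zeta-O(\varepsilon))N$. Thus, in each light block, Lemma 2.6 is used at least $(\zeta^2-O(\varepsilon))N$ times in expectation. Since $N\ell\ge(1/2-O(\varepsilon))B$, the block contributes at least $(1/2+c\zeta^2/2-O(\varepsilon))B$. ∎

### 2.6 Putting it together

*Proof of Theorem 1.2.* Choose $\delta>0$ with
$$3\delta\le\min\{1/128,\ 1/(80\ell_0^2),\ c\zeta^2/10\}.$$
Choose $\varepsilon$ so small that the $O(\varepsilon)$ terms in Lemmas 2.3, 2.5, and 2.7 are at most $\delta$. Neither constant depends on $R$. Let $p=1/2-\delta$, and consider a stochastic code with at least $2^{Rn}$ messages. We show that its error is at least $\delta/(2S)$.

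Condition each $P_m$ on its most likely signature, an event of probability at least $1/S$. Keep a set of at least $2^{Rn}/S$ messages for which this signature is the same. It suffices to force error at least $\delta/2$ for one of the conditioned distributions.

Call an output *long* if it has at least $(1/2+\delta)n$ bits. If the expected output length is at least $(1/2+2\delta)n$, the output is long with probability at least $\delta$. We turn any strategy into a $p$-channel by letting it stop deleting when its budget is used up. This does not change the executions with long output.

First, suppose that the skewed blocks have total length at least $n/2$. By Lemma 2.3, for each message, the channel outputs a word with at most $n/q$ runs with probability at least $\delta$. There are at most $2^{Rn/2}$ such words, so some message is not the decoding of any of them. This message has error at least $\delta$.

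Otherwise, Lemma 2.4 shows that Lemma 2.5 or Lemma 2.7 applies. We get two messages with a confusion of value at least $(1/2+2\delta)n$. Every long output has the same probability for both messages, and it is decoded wrongly for at least one of them. Hence, one of the two has error at least $\delta/2$. ∎

## 3 Deterministic codes

We now prove Theorem 1.3. The lower bound is Theorem 1.1. For the upper bound, set
$$\lambda=1-1/\sqrt2,\qquad p^*=1-2\lambda=\sqrt2-1 .$$
We use the signatures of Section 2.1 with $L=KT_0$, where the integer $T_0$ is chosen anew below.

### 3.1 A sharper index

For a word $w$ and a real number $T\ge0$, let $V_T(w)$ be the maximum, over all subsequences $u$ of $w$, of
$$|u|-T\cdot(\text{number of factors }10\text{ in }u).$$
Reversing $w$ changes $V_T(w)$ by at most $T$. Also, $V_T(ww')$ is within $T$ of $V_T(w)+V_T(w')$.

For a regular block, let $v(T)=\mathbb E_f[V_T(\text{cell})]/L$. This function is $1$-Lipschitz, and $v(0)=1$. The block is *fast* if $v(T_0)\le1-\lambda$, and *slow* otherwise.

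**Lemma 3.1.** *If two words have the same signature, then their blocks $x,y$ at the position of a fast block have a common subsequence of length at least $(1-p^*-O(\varepsilon))B$.*

*Proof.* Choose a multiple $T\le T_0$ of $1/K$ with $|v(T)-(1-\lambda)|\le\eta$. Replace every bit by $K$ copies and $T$ by $KT$. This multiplies $V_T$ by $K$. From a common subsequence of the new words, every $K$-th matched pair gives a common subsequence of the old ones. Hence, we may assume that $T$ is a positive integer. Every sub-block, of length $m$ say, has $(z\pm\eta)m$ zeros and $V_T=(1-\lambda\pm O(\eta))m$. Moreover, $T\le\eta m$.

*Two walks.* Let $A_1(t)=V_T(y_1\cdots y_t)$. Define $A_0(t)$ in the same way, but with an additional penalty $T$ if $u$ ends in a one. These values obey the usual dynamic program:

- a one raises $A_1$ by $1$ and replaces $A_0$ by $\max\{A_0,A_1-T\}$, using the new $A_1$;
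- a zero raises $A_0$ by $1$ and replaces $A_1$ by $\max\{A_1,A_0\}$, using the new $A_0$.

Thus, $\alpha=A_1-A_0$ is a walk on $\{0,\dots,T\}$. It moves up on a one and down on a zero, and it stays put if it would leave the range. A bit that moves $\alpha$ between $i-1$ and $i$ is *active at level $i$*. An active bit $a$ raises only $A_a$. An inactive bit raises both values.

Since $A_1$ grows at every bit except the active zeros, each sub-block has $(\lambda\pm O(\eta))m$ active zeros. Define $B_0,B_1$, and $\beta=B_1-B_0$ in the same way for the reversed word $\bar x$.

*Marked pairs.* Set
$$\psi(s,t)=\max\{A_0(t)+B_0(s),\ A_1(t)+B_1(s)-T\}.$$
This integer function is nondecreasing in both arguments. Call $(s,t)$ *marked* if $\bar x_s=y_t$ and $\psi(s,t)$ exceeds both $\psi(s-1,t)$ and $\psi(s,t-1)$. If two distinct marked pairs satisfy $s\le s'$ and $t\le t'$, then $\psi(s,t)<\psi(s',t')$. Hence, the marked pairs with a given value of $\psi$ form a common subsequence of $x$ and $y$.

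Suppose that $\bar x_s=y_t=1$. Stepping back over an inactive bit always lowers $\psi$. Stepping back over an active bit lowers $\psi$ if and only if $\alpha(t)+\beta(s)>T$. This inequality holds if one bit is active and the other is not, since the inactive bit has its walk at $T$. Thus, the pair is unmarked only if both bits are active, at levels $i,j$ with $i+j\le T$.

For two zeros, the condition is $\alpha(t)+\beta(s)<T$. In the same way, the pair is unmarked only if both bits are active, at levels $i,j$ with $i+j>T$.

*Counting.* Fix one sub-block of each word. Let $a_i$ and $b_j$ count their active zeros at levels $i$ and $j$. Active ones and active zeros of the same level alternate. Hence, the number of unmarked pairs of equal bits is at most
$$\sum_{i,j=1}^T(a_i+1)(b_j+1)=(\lambda^2+O(\eta))m^2 .$$
Since $z^2+(1-z)^2\ge1/2$, at least $(1/2-\lambda^2-O(\eta))m^2$ pairs are marked.

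On sub-block $k$ of $x$ and sub-block $l$ of $y$, both counted from the left, we have
$$\psi=(K-k+l)(1-\lambda)m\pm O(m),$$
because $\eta K=1$. At least $(1-\varepsilon)K/\varepsilon$ pairs of sub-blocks satisfy $0\le l-k<1/\varepsilon$. On these, $\psi$ takes at most $(1/\varepsilon+O(1))(1-\lambda)m$ values. Therefore, some value is shared by at least
$$(1-O(\varepsilon))\,\frac{1/2-\lambda^2}{1-\lambda}\,Km=(1-O(\varepsilon))(2-\sqrt2)\,Km$$
marked pairs. ∎

For a slow block, fix a subsequence that attains $V_{T_0}$ and call it the *sketch* of the block. It has length at least $(1-\lambda-O(\eta))B$. It has at most $2B/T_0+2$ runs, since $V_{T_0}\ge0$. Given $R>0$, we choose $T_0$ so large that, for each signature, there are at most $2^{Rn/2}$ possible lists of sketches.

### 3.2 Two attacks

*Proof of Theorem 1.3.* Let $p>p^*$ and $|C|\ge2^{Rn}$, and let $\varepsilon$ be small in terms of $p-p^*$. Divide the positions into $K$ *epochs* of length $n/K$. Every block lies within one epoch.

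*Pairing the codewords.* For each prefix $\pi$ that consists of whole epochs, we build a list $\mathcal L(\pi)$, starting with the longest prefixes. For a codeword $x$, set $\mathcal L(x)=\{x\}$. For a shorter prefix $\pi$, take the union of the lists of its extensions by one epoch. Pair up codewords of equal signature in this union for as long as possible. The at most $S$ remaining codewords form $\mathcal L(\pi)$.

All but at most $S$ codewords get paired. If $x$ is paired at $\pi$, set $\theta(x)=|\pi|$. Then $x$ lies in the list of its own prefix of length $\theta(x)+n/K$. Let $b(x)$ be the total length of the slow blocks after this prefix. Partners have the same $\theta$ and the same $b$.

We now assign a common subsequence to almost every codeword and a partner. In both cases below, we delete the epoch that follows position $\theta$ and all later irregular blocks. In the later fast blocks, we use Lemma 3.1.

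*Case 1: $b\le\theta$.* Keep the existing partners. Keep their common prefix of length $\theta$, and use the default in the later slow blocks. The number of deletions is at most
$$p^*(n-\theta-b)+b/2+O(\varepsilon n)\ \le\ p^*n+O(\varepsilon n),$$
because $1/2-p^*<p^*$.

*Case 2: $b>\theta$.* Pair these codewords anew. Partners must agree in $\theta$, in a majority letter of their first $\theta$ bits, in their signature, and in all their sketches. At most $2KS\cdot2^{Rn/2}=o(|C|)$ codewords remain unpaired. From the first $\theta$ bits, keep $\lceil\theta/2\rceil$ copies of the majority letter. In the later slow blocks, keep the sketches. The number of deletions is at most
$$\theta/2+p^*(n-\theta-b)+\lambda b+O(\varepsilon n)\ \le\ p^*n+O(\varepsilon n),$$
because $1/2-p^*<p^*-\lambda$.

*The channel.* The channel guesses $\theta$ uniformly. It also guesses one of three actions for the first $\theta$ bits: keep all of them, keep $\lceil\theta/2\rceil$ zeros, or keep $\lceil\theta/2\rceil$ ones. It performs this action and deletes the next epoch.

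It then picks a uniformly random member of the list of the prefix that it has read. Assuming that this member is the codeword, it produces the rest of the assigned common subsequence. If a guess proves wrong, it continues arbitrarily, and it never deletes more than $pn$ bits.

For each paired codeword, all guesses are correct with probability at least $1/(3KS)$. The channel then outputs the assigned subsequence, which the decoder gets wrong for at least one of the two partners. Thus, the error is at least $(1-o(1))/(6KS)$, which does not tend to zero. ∎

## 4 Conclusion

We have determined the zero-rate threshold for deterministic codes against online deletions, and we have shown that private randomness cannot raise it to $1/2$. Our constant $\delta$ is extremely small, and the value of $p_s$ in $[\sqrt2-1,\,1/2-\delta]$ remains open.

The obstacle is visible in Lemma 3.1, which reads one of the two words backwards. For deterministic codes, the channel can afford this by guessing the codeword. It would be interesting to know whether couplings like the one in Lemma 2.6 can replace this look-ahead without loss.
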